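\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Almost everywhere convergence of spherical partial sums]{Almost everywhere convergence of spherical partial sums beyond the Rademacher--Menshov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_Rf(x)=\sum_{|\xi|\le R}\widehat f(\xi)e^{2\pi ix\cdot\xi}$ be the spherical partial sums of a Fourier series on $\T^n$. By the Rademacher--Menshov theorem they converge almost everywhere if $\sum|\widehat f(\xi)|^2\log^2(2+|\xi|)<\infty$. We show that the factor $\log^2$ can be lowered in every dimension. For $n=2$ we prove that $S_Rf\to f$ a.e. provided that
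\[
\sum_{\xi\in\Z^2}|\widehat f(\xi)|^2\log^{a}(2+|\xi|)<\infty\quad\text{for some } a>5/6 .
\]
In particular, the Kolmogorov--Seliverstov--Plessner theorem holds for circular partial sums. For $n\ge3$ we replace $\log^2$ by a function of strictly smaller order. The same results hold for Fourier integrals. The proof applies a trace lemma to the level sets of the function which linearizes the maximal operator.
\end{abstract}
\maketitle

\section{Introduction}

The pointwise recovery of a function from its spherical Fourier sums is among the oldest questions in multidimensional harmonic analysis. For $f$ in $L^2(\T^n)$ or $L^2(\R^n)$ these sums are, respectively,
\[
S_Rf(x)=\sum_{\xi\in\Z^n,\ |\xi|\le R}\widehat f(\xi)e^{2\pi ix\cdot\xi},\qquad
S_Rf(x)=\int_{|\xi|\le R}\widehat f(\xi)e^{2\pi ix\cdot\xi}\,d\xi .
\]
When $n=1$, Carleson \cite{Ca} proved that $S_Rf\to f$ a.e. for all $f\in L^2$. For $n\ge2$ the corresponding statement, known as \emph{Luzin's problem for spherical sums}, is open; see the surveys \cite{AIN,Dy}. Convergence is known for radial functions on $\R^n$ \cite{Pr}, along lacunary sequences of radii \cite{CRV}, and outside the support of $f$ \cite{CS,As}. It is also known for the Bochner--Riesz means of any positive order.

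\subsection*{Weyl multipliers for spherical sums}
Progress on such a problem is traditionally measured by Weyl multipliers. A nondecreasing function $W\ge1$ on $[0,\infty)$ is a \emph{Weyl multiplier} if
\begin{equation}\label{weyl}
\sum_{\xi\in\Z^n}|\widehat f(\xi)|^2W(|\xi|)<\infty,\quad\text{respectively}\quad \int_{\R^n}|\widehat f(\xi)|^2W(|\xi|)\,d\xi<\infty,
\end{equation}
implies $S_Rf\to f$ a.e. In one dimension, the Rademacher--Menshov theorem on orthogonal series gives $W\sim\log^2$. Kolmogorov and Seliverstov, and independently Plessner, lowered this to $W\sim\log$ (see \cite[Chapter XIII]{Zy}), and Carleson's theorem says that $W=1$ suffices.

For $n\ge2$ the first of these steps is still available. We refer to \cite{AIN} for series, to Carbery and Soria \cite{CS} and Colzani, Meaney and Prestini \cite{CMP} for integrals, and to \cite{MMP} for Lie groups. As far as we know, however, no Weyl multiplier of smaller order than $\log^2$ has been found in any dimension $n\ge2$. The argument of Kolmogorov, Seliverstov and Plessner relies on the logarithmic growth of the Lebesgue constants, whereas the spherical Lebesgue constants grow like $R^{(n-1)/2}$. Bounds for Bochner--Riesz means of positive order, including the recently announced proof of the three-dimensional conjecture \cite{OA}, lose a small power of $R$ when applied to $S_R$. So they do not decide the power of the logarithm.

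\subsection*{Almost everywhere convergence}
Our main result goes below the Rademacher--Menshov multiplier in all dimensions.

\begin{thm}\label{th1}
The following hold both on $\T^n$ and on $\R^n$.
\begin{enumerate}
\item[(i)] If $n=2$, then $W(t)=\log^a(e+t)$ is a Weyl multiplier for every $a>5/6$.
\item[(ii)] If $n\ge3$, there is a Weyl multiplier with $W(t)=o(\log^2t)$ as $t\to\infty$.
\end{enumerate}
\end{thm}

The case $a=1$ of (i) is the Kolmogorov--Seliverstov--Plessner theorem for circular sums. We do not solve Luzin's problem, and we have no reason to think that $5/6$ is optimal. In (ii) we obtain no explicit rate.

Theorem \ref{th1} follows from a maximal estimate. Let $\Omega$ be $\T^n$ in the periodic case, and any unit cube in the case of $\R^n$.

\begin{thm}\label{th2}
Let $n\ge2$, let $N\ge16$ be a power of two, and suppose that $\widehat f$ is supported in $\{N\le|\xi|<2N\}$. Then, for $\lambda>0$,
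\[
\big|\{x\in\Omega:\ \sup_{R>0}|S_Rf(x)|>\lambda\}\big|\le \Lambda_n(N)^2\lambda^{-2}\|f\|_2^2,
\]
where $\Lambda_2(N)=C(\log N)^{5/12}(\log\log N)^2$, and $\Lambda_n(N)=o(\log N)$ for $n\ge3$.
\end{thm}

Let us deduce Theorem \ref{th1}. Fix a smooth nonincreasing function $\Phi$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. We write $m(|D|)$ for the operator with multiplier $m(|\xi|)$. For dyadic $N$, put $\sigma_N=\Phi(N^{-1}|D|-1)$ and $f_N=\one_{[N,2N)}(|D|)f$. Then
\[
S_Rf=\sigma_Nf-\sigma_Nf_N+S_Rf_N,\qquad N\le R<2N .
\]
Since $\sigma_N$ is a smooth approximate identity, $\sigma_Nf\to f$ a.e. Since $\sum_N\|\sigma_Nf_N\|_2^2<\infty$, we have $\sigma_Nf_N\to0$ a.e. If $\sum_N\Lambda_n(N)^2\|f_N\|_2^2<\infty$, then $\sup_R|S_Rf_N|\to0$ a.e. by Theorem \ref{th2} and the Borel--Cantelli lemma. This gives (i), and it gives (ii) with $W(t)=1+\max_{16\le N\le 16+t}\Lambda_n(N)^2$.

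Our approach has parallels in the theory of Bochner--Riesz means. Carbery, Rubio de Francia and Vega \cite{CRV} controlled the maximal means by square functions over thin spectral windows, and estimated these in weighted $L^2$ by a trace lemma; see \cite{HM} for a version on Heisenberg-type groups. Chen, Duong, He, Lee and Yan \cite{CDHLY} found an additional gain for the Hermite operator. A Hermite eigenfunction of high energy must spread out, so a fixed ball carries only a small part of its mass. They used this trace estimate where it is strong and a different estimate in the remaining regime. Balancing the two halved the summability index. We also use a trace estimate in one of two regimes, but we apply it to the set of points at which the supremum is attained in a given spectral window. This set is arbitrary, and only its local density will matter.

\subsection*{Maximal estimate at a finite resolution}
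For $j\ge0$, let $\D_j$ be the family of dyadic subintervals of $[1,2)$ of length $2^{-j}$. For an interval $I$ with left endpoint $a_I$, put
\[
\Phi_I(t)=\Phi\big((t-a_I)/|I|\big),
\]
and abbreviate $\Phi_I(|D|)f$ to $\Phi_If$. If $I'\subset I$, then $\Phi_{I'}-\Phi_I$ is bounded by $1$ and vanishes outside the interior of $I$. For $I\in\D_j$, $j\ge1$, with dyadic parent $I^*$, we set
\[
m_I=\Phi_I-\Phi_{I^*},\qquad M_I=m_I(|D|).
\]
Thus $m_I$ is supported in the closure of $I^*$, $|m_I^{(\alpha)}|\le C_\alpha|I|^{-\alpha}$, and
\begin{equation}\label{sq}
\sum_{I\in\D_j}m_I^2\le2 .
\end{equation}
The core of the paper is the next estimate.

\begin{prop}\label{main}
Let $n\ge 2$, $J\ge2$ and $\mathcal S_Jf=\max_{I\in\D_J}|\Phi_If|$. Then
\[
\|\mathcal S_Jf\|_{L^{2,\infty}(\R^n)}\le A_n(J)\|f\|_{L^2(\R^n)},
\]
where $A_2(J)=CJ^{5/12}(\log J)^2$, and $A_n(J)=o(J)$ for $n\ge3$.
\end{prop}

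Telescoping $\Phi_I$ along the ancestors of $I$ produces $J$ terms. Each is controlled by a square function through \eqref{sq}, and this gives the Rademacher--Menshov bound $CJ$. We improve on it by distinguishing two regimes. Where the set of points which select a given interval has small local density, a trace lemma makes the corresponding term negligible. Where the density is not small, it can be halved only a few times on average. Between these times, nearby points select the same interval, and many scales can be summed at once.

\subsection*{Basic estimates}
Let $\Q_j$ be the grid of dyadic cubes in $\R^n$ of side $2^{\lfloor j/2\rfloor}$. The first regime is handled by the following trace lemma.

\begin{lem}\label{trace}
Let $j\ge1$, $I\in\D_j$ and $0<\eta\le1$. Suppose that $|X\cap B|\le\eta|B|$ for all $B\in\Q_j$. Then, for every $\varepsilon>0$,
\[
\int_X|M_If|^2\le\|M_If\|_2^2\times
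\begin{cases}Cj\,\eta^{1/2},& n=2,\\ C_\varepsilon2^{\varepsilon j}\eta^{2/(n+1)},& n\ge3.\end{cases}
\]
\end{lem}

For $n\ge3$ this is a direct consequence of an inequality of Carbery, Iliopoulou and Wang \cite{CIW}. In the second regime we use that the maximal estimate holds without loss if the radius is constant on each cube of $\Q_j$.

\begin{lem}\label{local}
Let $j\ge0$, and let $\widehat f$ be supported in $\{1\le|\xi|\le2\}$. Then
\[
\sum_{B\in\Q_j}\ \max_{I\in\D_j}\int_B|\Phi_If|^2\le C\|f\|_2^2 .
\]
\end{lem}

These two lemmas already give $A_2(J)\le C(J\log J)^{1/2}$. To get below $J^{1/2}$ we need a form of C\'ordoba's $L^4$ estimate \cite{Co} which retains the $L^2$ norm of $M_If$.

\begin{lem}\label{four}
Let $n=2$, $j\ge1$ and $I\in\D_j$. Then, for $f\in L^2\cap L^\infty$,
\[
\|M_If\|_4^4\le Cj\,\|f\|_\infty^2\|M_If\|_2^2 .
\]
\end{lem}

\subsection*{Organization of the paper}
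The three lemmas are proved in Section 2. In Section 3 we group the scales into blocks and establish Proposition \ref{main}. In Section 4 we pass to the sharp cutoff and to the torus, and obtain Theorem \ref{th2}. Constants $C$ depend only on $n$ and on fixed cutoff functions.

\section{Some estimates for functions with spectrum in a thin shell}

Fix a Schwartz function $\phi$ with $|\phi|\ge1$ on $[-\frac12,\frac12]^n$ and with $\widehat\phi$ supported in $\{|\xi|\le1/100\}$. For a box $U$, let $\phi_U$ be the composition of $\phi$ with an affine map taking $U$ onto $[-\frac12,\frac12]^n$. When $U$ runs over a lattice tiling of $\R^n$, we have $\sum_U|\phi_U|^2\le C$.

We shall also use the following standard consequence of Bernstein's inequality. If $\widehat F$ is supported in a ball of radius $C2^{-j/2}$, then
\begin{equation}\label{bern}
\sum_{B\in\Q_j}|B|\sup_B|F|^2\le C\|F\|_2^2 .
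\end{equation}
For $j<10$, Lemma \ref{trace} follows from \eqref{bern}, and Lemma \ref{four} from $\|M_If\|_\infty\le C\|f\|_\infty$. We therefore assume $j\ge10$ in the proofs of these two lemmas.

\subsection{A bilinear estimate in the plane}
The material here goes back to Fefferman \cite{Fe1} and C\'ordoba \cite{Co}. We arrange it by a Whitney decomposition as in \cite{TVV}.

Let $n=2$, $\delta=2^{-j}$ and $F=M_If$. Then $\widehat F$ is supported in $\{r\le|\xi|\le r+2\delta\}$ for some $r\in[1,2]$. Consider the dyadic arcs $\tau$ of the unit circle with lengths $s=2\pi2^{-l}$, $4\le l\le\lfloor j/2\rfloor$. The shortest arcs are denoted by $\theta$. Their length $s_0$ satisfies $\delta^{1/2}\le s_0\le C\delta^{1/2}$.

Choose a nonnegative smooth partition of unity $\{\chi_\theta\}$, homogeneous of degree zero, such that $\chi_\theta$ is supported in the directions within $s_0/10$ of $\theta$, and $|\partial^\alpha\chi_\theta|\le C_\alpha\delta^{-|\alpha|/2}$ for $1\le|\xi|\le2$. Put $\chi_\tau=\sum_{\theta\subset\tau}\chi_\theta$ and $F_\tau=\chi_\tau(D)F$. For each $s$,
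\begin{equation}\label{orth}
\sum_{|\tau|=s}\|F_\tau\|_2^2\le\|F\|_2^2 .
\end{equation}
The function $F$ is the sum of the sixteen functions $F_{\tau_0}$ with $|\tau_0|=\pi/8$, and it suffices to estimate each of them. Summing over arcs contained in $\tau_0$, we have
\begin{equation}\label{whit}
F_{\tau_0}^2=\sum_{\theta\approx\theta'}F_\theta F_{\theta'}+\sum_s\ \sum_{\tau\sim\tau',\ |\tau|=s}F_\tau F_{\tau'} .
\end{equation}
Here $\theta\approx\theta'$ means that the arcs are equal or adjacent. The relation $\tau\sim\tau'$ means that the arcs have the same length and are not adjacent, but have adjacent parents. Each arc has $O(1)$ partners, and there are at most $j$ values of $s$.

\begin{lem}\label{bil}
Let $\tau\sim\tau'$ have length $s$, let $e$ be the center of $\tau$, and let $s^{-2}\le\ell\le\delta^{-1}$. If $U$ is a rectangle with sides $\ell$ in the direction $e$ and $s\ell$ in the direction $e^\perp$, then
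\[
\int_U|F_\tau F_{\tau'}|^2\le C|U|^{-1}\|\phi_UF_\tau\|_2^2\,\|\phi_UF_{\tau'}\|_2^2 .
\]
\end{lem}

\begin{proof}
If $\zeta$ lies in the support of $\widehat{\phi_U}$, then $|\zeta\cdot e|\le\ell^{-1}$ and $|\zeta|\le(100s\ell)^{-1}\le s/100$. So, for $\xi$ in the support of $\widehat{F_\tau}$ or $\widehat{F_{\tau'}}$,
\[
\big||\xi+\zeta|-|\xi|\big|\le C\big(|\zeta\cdot e|+s|\zeta|+|\zeta|^2\big)\le C\ell^{-1}.
\]
Hence the Fourier supports $\Sigma$, $\Sigma'$ of $\phi_UF_\tau$, $\phi_UF_{\tau'}$ lie in $\{||\xi|-r|\le C\ell^{-1}\}$. The angle between a point of $\Sigma$ and a point of $\Sigma'$ is between $s/2$ and $1$.

Fix $z\in\R^2$. On $\Sigma\cap(z-\Sigma')$ the map $\xi\mapsto(|\xi|,|z-\xi|)$ is at most two-to-one. Its Jacobian is, up to sign, the sine of the angle between $\xi$ and $z-\xi$. Therefore
\[
|\Sigma\cap(z-\Sigma')|\le Cs^{-1}\ell^{-2}=C|U|^{-1}.
\]
Now apply Plancherel's theorem to $(\phi_UF_\tau)(\phi_UF_{\tau'})$, and the Cauchy--Schwarz inequality to the resulting convolution.
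\end{proof}

\subsection{Proof of Lemma \ref{trace}: Trace lemma for sparse sets}
Let first $n=2$. By \eqref{bern}, $\int_X|F_\theta|^2\le C\eta\|F_\theta\|_2^2$. For $\tau\sim\tau'$ we tile the plane by rectangles $U$ as in Lemma \ref{bil}, with $\ell=s^{-1}\delta^{-1/2}$. Both sides of $U$ are at least $\delta^{-1/2}$, so $|X\cap U|\le C\eta|U|$. Thus
\[
\int_X|F_\tau F_{\tau'}|\le C\eta^{1/2}\sum_U\|\phi_UF_\tau\|_2\|\phi_UF_{\tau'}\|_2\le C\eta^{1/2}\|F_\tau\|_2\|F_{\tau'}\|_2 .
\]
Inserting these bounds in \eqref{whit} and using \eqref{orth} for each $s$, we obtain the claim.

Now let $n\ge3$, and let $\sigma$ be surface measure on the unit sphere. The main inequality of \cite{CIW}, which rests on refined decoupling, states that for every $\varepsilon>0$, every ball $B_R$ of radius $R\ge1$ and every weight $w\ge0$,
\begin{equation}\label{ciw}
\int_{B_R}|\widehat{g\,d\sigma}|^2w\le C_\varepsilon R^\varepsilon\sup_T\Big(\int_Tw^{\frac{n+1}2}\Big)^{\frac2{n+1}}\int|g|^2d\sigma .
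\end{equation}
The supremum is over all tubes of dimensions $R^{1/2}\times\dots\times R^{1/2}\times R$. By dilation, the same holds uniformly for spheres of radii in $[\frac12,3]$.

Take $w=\one_X$ and $R=C2^j$. Since $|X\cap T|\le C\eta R^{(n+1)/2}$, the factor in front of $\int|g|^2d\sigma$ is at most $C_\varepsilon2^{(1+\varepsilon)j}\eta^{2/(n+1)}$. Let $U$ be a cube of side $2^j$ and $F=M_If$. The Fourier transform of $\phi_UF$ is supported in a shell of thickness $C2^{-j}$. We write $\phi_UF$ as an integral over spheres, use the Cauchy--Schwarz inequality in the radius, and apply \eqref{ciw} to each sphere. This gives
\[
\int_{X\cap U}|\phi_UF|^2\le C_\varepsilon2^{\varepsilon j}\eta^{2/(n+1)}\|\phi_UF\|_2^2 .
\]
Summation over a tiling finishes the proof. \qed

\subsection{Proof of Lemma \ref{local}}
Cut frequency space into cubes $\omega$ of side $2^{-\lfloor j/2\rfloor}$, and put $f_\omega=\one_\omega(D)f$. For fixed $B\in\Q_j$ and $I\in\D_j$, the functions $\phi_B\Phi_If_\omega$ have boundedly overlapping Fourier supports. Hence
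\[
\max_{I\in\D_j}\int_B|\Phi_If|^2\le C\sum_\omega\int|\phi_B|^2\max_{I\in\D_j}|\Phi_If_\omega|^2 .
\]
After summing in $B$, it remains to show that
\begin{equation}\label{cap}
\big\|\max_{I\in\D_j}|\Phi_If_\omega|\big\|_2\le C\|f_\omega\|_2 .
\end{equation}
Let $e$ be the direction of some point of $\omega\cap\{1\le|\xi|\le2\}$. On this set,
\[
0\le|\xi|-e\cdot\xi=\tfrac12|\xi|\,\big|\xi/|\xi|-e\big|^2\le C2^{-j}.
\]
So, on the support of $\widehat{f_\omega}$, the multiplier $d_I(\xi)=\Phi_I(|\xi|)-\one_{\{e\cdot\xi\le a_I\}}$ vanishes unless $|e\cdot\xi-a_I|\le C2^{-j}$. It follows that $\sum_{I\in\D_j}\|d_I(D)f_\omega\|_2^2\le C\|f_\omega\|_2^2$.

The Carleson--Hunt theorem on the line \cite{Ca,Hu,KT} says that $g\mapsto\sup_a|\one_{(-\infty,a]}(D)g|$ is bounded on $L^2(\R)$. Applied on the lines parallel to $e$, it bounds $\sup_a|\one_{\{e\cdot D\le a\}}f_\omega|$ in $L^2(\R^n)$. This proves \eqref{cap}. \qed

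\subsection{Proof of Lemma \ref{four}}
We use \eqref{whit} again, now with the largest rectangles allowed in Lemma \ref{bil}. These are planar versions of the wave envelopes of \cite{GWZ}.

If $\xi,\xi'$ lie in the support of $\widehat F$ and form an angle $\gamma\le1$, then $|\xi+\xi'|=2r\cos(\gamma/2)+O(\delta)$. For a pair $\tau\sim\tau'$ we have $\gamma\sim s$ and $s^2\ge\delta$. So the modulus of $\xi+\xi'$ determines $s$ up to $O(1)$ choices, and its direction then determines $\tau$ up to $O(1)$ choices. The direction likewise determines $\theta$ in the first sum of \eqref{whit}. Thus the terms of \eqref{whit} have boundedly overlapping Fourier supports, and
\begin{equation}\label{bio}
\|F_{\tau_0}\|_4^4\le C\sum_{\theta\approx\theta'}\|F_\theta F_{\theta'}\|_2^2+C\sum_s\sum_{\tau\sim\tau',\ |\tau|=s}\|F_\tau F_{\tau'}\|_2^2 .
\end{equation}
The multiplier $m_I(|\xi|)\chi_{\theta'}(\xi)$ is a normalized bump on a $\delta\times\delta^{1/2}$ rectangle. Therefore $\|F_{\theta'}\|_\infty\le C\|f\|_\infty$, and the first sum is at most $C\|f\|_\infty^2\|F\|_2^2$.

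For $\tau\sim\tau'$, let $U$ be as in Lemma \ref{bil} with $\ell=\delta^{-1}$, and put $\mu(\xi)=m_I(|\xi|)\chi_{\tau'}(\xi)$. On the support of $\mu$ we have $\partial_{e^\perp}|\xi|=O(s)$. Together with $s^2\ge\delta$, this gives
\[
\big|(\delta\partial_e)^\alpha(\delta s^{-1}\partial_{e^\perp})^{\alpha'}\mu\big|\le C,\qquad\alpha+\alpha'\le2 .
\]
In coordinates where $U$ is the unit square, $\mu$ is therefore bounded in $C^2$. Multiplication by $\mu$ is then bounded on the Sobolev space $H^2$, and by duality on $H^{-2}$. In other words, $\mu(D)$ is bounded on $L^2((1+|x|)^{-4}dx)$. As this weight is integrable, we conclude in the original coordinates that
\[
\|\phi_UF_{\tau'}\|_2^2\le C|U|\,\|f\|_\infty^2 .
\]
Applying Lemma \ref{bil} and summing over a tiling, we get $\|F_\tau F_{\tau'}\|_2^2\le C\|f\|_\infty^2\|F_\tau\|_2^2$. The lemma follows from \eqref{bio} and \eqref{orth}. \qed

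\section{Proof of Proposition \ref{main}}

We may assume that $J$ is a power of two. Indeed, if $J\le J'<2J$, choose in each $I\in\D_J$ an interval $I'\in\D_{J'}$. The multipliers $\Phi_I-\Phi_{I'}$ have disjoint supports, so $\mathcal S_Jf\le\mathcal S_{J'}f+g$ with $\|g\|_2\le\|f\|_2$.

\subsection{Reduction to blocks of scales}
Let $\|f\|_2=1$, and let $G\subset\R^n$ have finite positive measure. For $x\in G$, choose measurably $I_J(x)\in\D_J$ with $\mathcal S_Jf(x)=|\Phi_{I_J(x)}f(x)|$. For $0\le j\le J$, let $I_j(x)\in\D_j$ be the interval containing $I_J(x)$, and let $B_j(x)\in\Q_j$ be the cube containing $x$. Define
\[
X_I=\{x\in G:I_J(x)\subset I\},\qquad p(I,B)=\frac{|X_I\cap B|}{|B|},
\]
and $p_{i,j}(x)=p(I_i(x),B_j(x))$. Note that $p_{i,j}(x)$ is nonincreasing in $i$. The use of such densities goes back to Fefferman's proof of Carleson's theorem \cite{Fe2}.

Fix $0<\eta\le1$, to be chosen later, and put $L=\log(2/\eta)$. A \emph{block} is a set of integers $\beta=(i,j]\subset(0,J]$ whose length $|\beta|=j-i$ is a power of two dividing $i$. We say that, at the point $x\in G$, the block $\beta=(i,j]$ is
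\begin{itemize}
\item \emph{sparse} if $p_{l,l}(x)\le\eta$ for all $l\in\beta$;
\item \emph{stable} if $p_{j,j}(x)>\frac12p_{i,j}(x)$;
\item \emph{critical} if it is neither sparse nor stable.
\end{itemize}
Let $Y_\beta$ be the set where $\beta$ is critical. The next lemma is proved by telescoping an entropy, in the manner of the Bellman function method.

\begin{lem}\label{entropy}
For each length $k$, we have $\sum_{|\beta|=k}|Y_\beta|\le16L|G|$.
\end{lem}

\begin{proof}
For $t\in[0,1]$ put $u(t)=\log\frac2{t+\eta}$ and $h(t)=tu(t)$. Then $u$ is decreasing, $0\le u\le L$, and $h''(t)\le-1/(t+\eta)$. Define
\[
H(i,j)=\int_Gu(p_{i,j}(x))\,dx=\sum_{I\in\D_i}\sum_{B\in\Q_j}|B|\,h(p(I,B)).
\]
Since $0\le H\le L|G|$, it suffices to prove, for $\beta=(i,j]$, that
\begin{equation}\label{incr}
|Y_\beta|\le16\big(H(j,j)-H(i,i)\big).
\end{equation}
Split $Y_\beta=Y'\cup Y''$, where $p_{i,j}>\eta/2$ on $Y'$ and $p_{i,j}\le\eta/2$ on $Y''$.

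We have $u(p_{j,j})\ge u(p_{i,j})$ on $G$. On $Y'$ the block is not stable, so
\[
u(p_{j,j})-u(p_{i,j})\ge\log\frac{p_{i,j}+\eta}{p_{i,j}/2+\eta}\ge\log\frac65>\frac1{16}.
\]
Hence $|Y'|\le16(H(j,j)-H(i,j))$.

To estimate $|Y''|$, fix $I\in\D_i$ and $B\in\Q_j$, and write $p=p(I,B)$. The function $\gamma(t)=h(p)+h'(p)(t-p)-h(t)$ is nonnegative and convex. Since $p$ is the average of $p(I,B'')$ over the cubes $B''\in\Q_i$ in $B$, the contribution of the pair $(I,B)$ to $H(i,j)-H(i,i)$ equals
\[
d(I,B)=\sum_{B''\in\Q_i,\ B''\subset B}|B''|\,\gamma(p(I,B''))\ge0 .
\]
Suppose that $Y''$ meets $X_I\cap B$. Then $p\le\eta/2$, and Taylor's formula gives
\[
\gamma(t)\ge\frac{(t-p)^2}{2(t+\eta)}\ge\frac t{16},\qquad \eta\le t\le1 .
\]
Let $\mathcal F$ consist of the maximal cubes $B'\subset B$ in $\bigcup_{l\in\beta}\Q_l$ with $p(I,B')>\eta$. At a point of $Y''$ the block is not sparse, so $p_{i,l}\ge p_{l,l}>\eta$ for some $l\in\beta$. Hence $\mathcal F$ covers $Y''\cap X_I\cap B$. By Jensen's inequality on each $B'\in\mathcal F$,
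\[
d(I,B)\ge\sum_{B'\in\mathcal F}|B'|\,\gamma(p(I,B'))\ge\frac1{16}\sum_{B'\in\mathcal F}|X_I\cap B'|\ge\frac1{16}|Y''\cap X_I\cap B| .
\]
Summing over $I$ and $B$ yields $|Y''|\le16(H(i,j)-H(i,i))$, and \eqref{incr} follows.
\end{proof}

For each $x\in G$, consider the blocks which are not critical at $x$ or have length one, and \emph{select} the maximal ones. The selected blocks partition $(0,J]$. Let $Z_\beta$ be the set of $x\in G$ at which $\beta$ is selected and is not sparse. If $|\beta|>1$, then $\beta$ is stable on $Z_\beta$. If $|\beta|<J$, then the parent of $\beta$ is critical on $Z_\beta$. By Lemma \ref{entropy}, for every $k$,
\begin{equation}\label{pack}
\sum_{|\beta|=k}|Z_\beta|\le32L|G| .
\end{equation}
For $\beta=(i,j]$ put
\[
T_\beta f(x)=\sum_{l\in\beta}M_{I_l(x)}f(x)=\Phi_{I_j(x)}f(x)-\Phi_{I_i(x)}f(x).
\]
Summing over the selected blocks, we obtain on $G$
\begin{equation}\label{dec}
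\mathcal S_Jf\le|\Phi_{[1,2)}f|+\mathcal Ef+\sum_\beta\one_{Z_\beta}|T_\beta f|,
\end{equation}
where
\[
\mathcal Ef(x)=\sum_{l=1}^J\one_{\{p_{l,l}\le\eta\}}(x)\,|M_{I_l(x)}f(x)| .
\]

\subsection{The sparse part}
For $I\in\D_l$, the set $X_I\cap\{p_{l,l}\le\eta\}$ has density at most $\eta$ in every cube of $\Q_l$. We apply Lemma \ref{trace} to this set, and sum over $I\in\D_l$ by \eqref{sq}. Summing the resulting norms over $l$ gives
\begin{equation}\label{sparse}
\|\mathcal Ef\|_{L^2(G)}\le
\begin{cases}CJ^{3/2}\eta^{1/4},& n=2,\\ C_\varepsilon J\,2^{\varepsilon J/2}\eta^{1/(n+1)},& n\ge3.\end{cases}
\end{equation}

\subsection{Long blocks}
The following bound holds for all lengths. It improves as the length grows.

\begin{lem}\label{long}
For each length $k$,
\[
\sum_{|\beta|=k}\int_{Z_\beta}|T_\beta f|\le C(JL/k)^{1/2}|G|^{1/2}.
\]
\end{lem}

\begin{proof}
We claim that $\|T_\beta f\|_{L^2(Z_\beta)}\le C$. If $k=1$, this follows from \eqref{sq}. Let $k>1$ and $\beta=(i,j]$, and fix $I\in\D_i$ and $B\in\Q_j$. For $x\in Z_\beta\cap X_I\cap B$, stability says that $X_{I_j(x)}$ occupies more than half of $X_I\cap B$. At most one interval of $\D_j$ has this property. So $I_j(x)$ is constant on $Z_\beta\cap X_I\cap B$.

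Moreover, on $X_I$ we have $T_\beta f=\Phi_{I_j(x)}f_I-\Phi_If_I$, where $f_I=\one_I(|D|)f$. By Lemma \ref{local},
\[
\int_{Z_\beta\cap X_I}|T_\beta f|^2\le2\sum_{B\in\Q_j}\max_{I'\in\D_j}\int_B|\Phi_{I'}f_I|^2+2\|f_I\|_2^2\le C\|f_I\|_2^2 .
\]
Summing over $I\in\D_i$ proves the claim.

There are $J/k$ blocks of length $k$. By the claim, the Cauchy--Schwarz inequality and \eqref{pack}, the sum in the lemma is at most
\[
C\sum_{|\beta|=k}|Z_\beta|^{1/2}\le C(J/k)^{1/2}(L|G|)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Short blocks in the plane}
For $1\le k\le J$, define
\[
\mathcal M_kf=\max\big\{|\Phi_{I'}f-\Phi_If|:\ I\in\D_i,\ I'\in\D_j,\ I'\subset I,\ 0\le i<j\le\min(i+k,J)\big\}.
\]
We estimate this operator by the $TT^*$ method of Kolmogorov, Seliverstov and Plessner. Lemma \ref{four} takes the place of the bound for the Lebesgue constants.

\begin{lem}\label{short}
If $n=2$, then $\int_G\mathcal M_kf\le Ck^{1/2}J^{1/3}|G|^{1/2}$.
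\end{lem}

\begin{proof}
For each $x\in G$ choose measurably a maximizing pair. The corresponding difference is the sum of $M_If(x)$ over a chain $\mathcal C(x)$ of at most $k$ nested intervals of consecutive generations. Choose $g$ with $|g|=\one_G$ which has the phase of this sum. Put
\[
g_I=g\,\one_{\{x\in G:\,I\in\mathcal C(x)\}},\qquad \Gamma_l=\sum_{I\in\D_l}M_Ig_I,\qquad V_l=\Gamma_1+\dots+\Gamma_l,\quad V_0=0 .
\]
Then $\int_G\mathcal M_kf=\langle f,V_J\rangle$, and for every $q\in[1,\infty)$,
\begin{equation}\label{gI}
\sum_I\|g_I\|_q^q\le k|G| .
\end{equation}
Let $K=1+|G|^{-1}\max_l\|V_l\|_2^2$, which is finite. We must show that $K\le CkJ^{2/3}$.

We have $\|V_l\|_2^2-\|V_{l-1}\|_2^2=\|\Gamma_l\|_2^2+2\operatorname{Re}\langle\Gamma_l,V_{l-1}\rangle$. By \eqref{sq} and \eqref{gI}, $\sum_l\|\Gamma_l\|_2^2\le2k|G|$. Hence
\begin{equation}\label{tt}
K|G|\le3k|G|+2\sum_{l=1}^J\sum_{I\in\D_l}|\langle g_I,M_IV_{l-1}\rangle| .
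\end{equation}

Let $I\in\D_l$ have center $c_I$. We freeze the coarser multipliers at $c_I$ and write
\[
M_IV_{l-1}=M_Ib_I+\rho_I,\qquad b_I=\sum_{|I'|>|I|}m_{I'}(c_I)\,g_{I'} .
\]
At a point $x\in G$, the numbers $m_{I'}(c_I)$ with $I'\in\mathcal C(x)$ and $|I'|>|I|$ telescope. Their sum is zero or a difference of two values of $\Phi$. Therefore $|b_I|\le\one_G$.

If $|I'|>|I|$, then $m_{I'}$ vanishes on $I^*$ unless $I^*\subset(I')^*$. This leaves two intervals $I'$ in each generation, and for them $|m_{I'}-m_{I'}(c_I)|\le C|I|/|I'|$ on $I^*$. So $\|\rho_I\|_2\le C\sum_{I'}(|I|/|I'|)\|M_Ig_{I'}\|_2$, the sum being over these intervals. By the Cauchy--Schwarz inequality, \eqref{sq} and \eqref{gI},
\begin{equation}\label{rho}
\sum_I\|\rho_I\|_2^2\le C\sum_{I'}\ \sum_{|I|<|I'|}\frac{|I|}{|I'|}\|M_Ig_{I'}\|_2^2\le C\sum_{I'}\|g_{I'}\|_2^2\le Ck|G| .
\end{equation}
In particular, $\sum_I|\langle g_I,\rho_I\rangle|\le Ck|G|$.

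From \eqref{sq}, \eqref{rho} and $k\le J$ we also get
\[
\sum_I\|M_Ib_I\|_2^2\le C\sum_{l=1}^J\|V_{l-1}\|_2^2+Ck|G|\le CJK|G| .
\]
Since $|b_I|\le1$, Lemma \ref{four} gives $\sum_I\|M_Ib_I\|_4^4\le CJ^2K|G|$. By H\"older's inequality and \eqref{gI} with $q=4/3$,
\[
\sum_I|\langle g_I,M_Ib_I\rangle|\le C(k|G|)^{3/4}(J^2K|G|)^{1/4}.
\]
Returning to \eqref{tt}, we find $K\le Ck+Ck^{3/4}J^{1/2}K^{1/4}$. This implies $K\le CkJ^{2/3}$.
\end{proof}

\subsection{Completion of the proof}
Let $\lambda>0$, and take for $G$ any subset of $\{\mathcal S_Jf>\lambda\}$ of finite positive measure. It suffices to show that $\lambda|G|^{1/2}\le A_n(J)$. The first term of \eqref{dec} has $L^2$ norm at most $1$.

Suppose that $n\ge3$. Given $\varepsilon>0$, choose $\eta=2^{-(n+1)\varepsilon J}$. Then $L\le C(1+\varepsilon J)$, and \eqref{sparse} is at most $C_\varepsilon J2^{-\varepsilon J/2}\le C_\varepsilon'$. Integrate \eqref{dec} over $G$, and sum Lemma \ref{long} over $k=1,2,4,\dots,J$. This gives
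\[
\lambda|G|^{1/2}\le1+C_\varepsilon'+C(JL)^{1/2}\le1+C'_\varepsilon+CJ^{1/2}+C\varepsilon^{1/2}J,
\]
with $C$ independent of $\varepsilon$. Since $\varepsilon$ is arbitrary, we may take $A_n(J)=o(J)$.

Suppose that $n=2$. Choose $\eta=J^{-6}$. Then $L\le C\log J$, and \eqref{sparse} is at most $C$. By \eqref{pack} and Chebyshev's inequality, the set
\[
G'=\Big\{x\in G:\ \sum_\beta\one_{Z_\beta}(x)\le64L(1+\log_2J)\Big\}
\]
has measure at least $|G|/2$. Let $1\le k_0\le J$ be an integer. On $G'$ we have
\[
\sum_{|\beta|\le k_0}\one_{Z_\beta}|T_\beta f|\le C(\log J)^2\mathcal M_{k_0}f .
\]
Integrate \eqref{dec} over $G'$. We use Lemma \ref{short} for these blocks and Lemma \ref{long} for the blocks with $|\beta|>k_0$, and obtain
\begin{equation}\label{bal}
\lambda|G|^{1/2}\le C+C(\log J)^2k_0^{1/2}J^{1/3}+C(J\log J/k_0)^{1/2}.
\end{equation}
With $k_0=\lceil J^{1/6}\rceil$, the right-hand side is at most $CJ^{5/12}(\log J)^2$. \qed

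\begin{rem}
The choice $k_0\sim J^{1/6}$ equates the powers of $J$ in the last two terms of \eqref{bal}. The threshold $\eta$ is the largest density at which the trace lemma absorbs the sum over all scales. For $n\ge3$ the lack of a rate comes only from the factor $R^\varepsilon$ in \eqref{ciw}. If it were replaced by $\exp(C\log^\kappa R)$ with $0<\kappa<1$, we could take $L\sim J^\kappa$, and the proof would give the Weyl multiplier $\log^{1+\kappa}$.
\end{rem}

\section{Proof of Theorem \ref{th2}}

By dilation, Proposition \ref{main} holds with the same constant for the dyadic subintervals of $[N,2N)$ of length $2^{-J}N$. Under the hypothesis of Theorem \ref{th2}, only the radii $N\le R<2N$ need to be considered, together with $f$ itself.

\subsection{Fourier integrals}
Take $2^J=N$, so that the intervals $I$ have length one. Let $\sigma_r$ be surface measure on $\{|\xi|=r\}$, and put
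\[
E_rf(x)=\int\widehat f(\xi)e^{2\pi ix\cdot\xi}\,d\sigma_r(\xi).
\]
For $R\in I$ we have $|S_Rf-\Phi_If|\le\int_I|E_rf|\,dr$. Therefore
\[
\sup_{N\le R<2N}|S_Rf|\le\max_I|\Phi_If|+\Big(\int_N^{2N}|E_rf|^2dr\Big)^{1/2}.
\]
The classical trace lemma states that, for a unit cube $\Omega$ and uniformly in $r$,
\[
\int_\Omega|E_rf|^2\le C\int|\widehat f|^2d\sigma_r .
\]
(By duality, it follows from the fact that every unit ball has $\sigma_r$-measure at most $C$.) So the last term has norm at most $C\|f\|_2$ in $L^2(\Omega)$. The theorem follows with $\Lambda_n(N)=C(1+A_n(\log_2N))$.

\subsection{Fourier series}
Let $U=[0,16N]^n$ and $\epsilon=1/(16N)$. Regard $f$ as a periodic function, and put $F=\phi_Uf$. Then $\|F\|_{L^2(\R^n)}^2\le C|U|\,\|f\|_{L^2(\T^n)}^2$, and $\widehat F$ is supported within distance $\epsilon/100$ of the frequencies of $f$.

Let $N\le R<2N$ and $q=\lfloor R^2\rfloor$. The interval $(\sqrt q,\sqrt{q+1})$ lies in $[N,2N]$, has length at least $4\epsilon$, and contains no number $|\xi|$ with $\xi\in\Z^n$. It contains a dyadic interval $I$ of length $\epsilon$ at distance at least $\epsilon$ from both endpoints. For this interval,
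\[
\Phi_IF=\phi_U\,S_Rf .
\]
Hence $\sup_R|S_Rf|\le\max_I|\Phi_IF|$ on $U$, where $I$ ranges over the dyadic subintervals of $[N,2N)$ of length $\epsilon$. We apply Proposition \ref{main} with $2^J=16N^2$. Since $U$ consists of $|U|$ periods,
\[
|U|\,\big|\{x\in\T^n:\ \sup_R|S_Rf(x)|>\lambda\}\big|\le CA_n(J)^2\lambda^{-2}|U|\,\|f\|_2^2 .
\]
As $J=2\log_2N+4$, this proves Theorem \ref{th2} on $\T^n$. \qed

\end{document}
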